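\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,latexsym}
\title{Classification of the conducting channels\\ of disordered wires}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{proposi}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\WM}{{\mathbb W}}
\newcommand{\Jj}{{\cal J}}
\newcommand{\Ww}{{\cal W}}
\newcommand{\Vv}{{\cal V}}
\newcommand{\Rr}{{\cal R}}
\newcommand{\Cc}{{\cal C}}
\newcommand{\Oo}{{\cal O}}
\newcommand{\Xx}{{\cal X}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fr}{{\mathfrak r}}
\newcommand{\fp}{{\mathfrak p}}
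\newcommand{\fa}{{\mathfrak a}}
\newcommand{\one}{{\bf 1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Proof}{\noindent {\bf Proof.} }
\newcommand{\eop}{\hfill $\Box$\vspace{.2cm}}

\begin{document}

\maketitle

\begin{abstract}
Dirac, Schr\"odinger and Jacobi operators with finitely many channels and independent, identically distributed cells are studied without any hypothesis on how the disorder couples the channels. Such an operator is shown to have absolutely continuous spectrum if and only if the Weyl matrices of any two configurations differ by a singular matrix. The maximal rank of this difference is a lower bound on the number of positive Lyapunov exponents at all but countably many energies. Both results follow from a structure theorem for the Zariski closure of the transfer matrices. It leaves exactly three mechanisms for a conducting channel: an imbalance of right and left movers, the group SO$^*(2n)$ with odd $n$, and the exterior powers of SU$(n,1)$. The last one yields an irreducible wire with real coefficients, ten channels and absolutely continuous spectrum of multiplicity eight.
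\end{abstract}

\vspace{.5cm}

\section{Introduction}

This paper determines which quasi-one-dimensional operators with independent disorder have absolutely continuous spectrum. By a {\it wire} with $L$ channels we mean one of three operators. The first is the Dirac operator on $L^2(\RR,\CC^{2L})$,
\begin{equation}
\label{eq-Dirac}
H\;=\;\Jj\,\partial\,+\,\Ww\,+\,\sum_{j\in\ZZ}\Vv_j\,\delta_{j}\;,
\qquad
\Jj\;=\;\begin{pmatrix} 0 & -\one \\ \one & 0 \end{pmatrix}\;.
\end{equation}
Here $\Ww$ is hermitian and locally integrable, and the hermitian matrices $\Vv_j$ stand for the jump conditions $\psi(j+)=e^{\Jj\Vv_j}\psi(j-)$, as in \cite{SS}. The other two are the Schr\"odinger operator on $L^2(\RR,\CC^L)$ and the Jacobi matrix on $\ell^2(\ZZ,\CC^L)$,
$$
H\;=\;-\partial^2+V\;,\qquad
(H\psi)_j\;=\;-A_j\psi_{j+1}-A_{j-1}^*\psi_{j-1}+V_j\psi_j\;,
$$
where the potential is hermitian and bounded by a fixed constant, and the $A_j$ are invertible. The coefficients attached to $[j,j+1)$ form the {\it cell} $\sigma_j$. Functions on a cell carry the $L^1$-topology. We assume that the cells are independent and identically distributed, with a law of compact support $\Sigma$. There is no further assumption; for instance, $\Sigma$ may consist of two points.

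A configuration $\omega=(\sigma_j)_{j\in\ZZ}\in\Sigma^\ZZ$ is called {\it typical} if every finite string of elements of $\Sigma$ occurs, up to arbitrarily small errors, in each of the two halves of $\omega$. Almost every configuration is typical. At an energy $E\in\RR$ the $2L$ Lyapunov exponents $\gamma_1^E\geq\ldots\geq\gamma^E_{2L}$ are symmetric about zero, and we write $2k(E)$ for the number of those that vanish. Finally let $M^z(\omega)$ be the $L\times L$ Weyl matrix of the right half-line. We define the {\it backscattering rank} of the wire by
\begin{equation}
\label{eq-rank}
r\;=\;\max\left\{\rank\bigl(M^z(\omega)-M^z(\omega')\bigr)\;\big|\;\omega,\omega'\in\Sigma^\ZZ,\;\Im m(z)>0\right\}\;.
\end{equation}
Reflection matrices in place of Weyl matrices give the same number. The first main result is:

\begin{theo}
\label{theo-main}
For every wire and every typical configuration the following hold.

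\vspace{.1cm}

\noindent {\rm (i)} At all but countably many $E\in\RR$ at least $r$ Lyapunov exponents are positive, that is, $k(E)\leq L-r$.

\vspace{.1cm}

\noindent {\rm (ii)} The absolutely continuous spectrum of $H$ has multiplicity $2k(E)$ at Lebesgue almost every $E$.

\vspace{.1cm}

\noindent {\rm (iii)} The absolutely continuous spectrum of $H$ is non-empty if and only if $r<L$.

\vspace{.1cm}

\noindent {\rm (iv)} For Schr\"odinger operators, and for Dirac operators with $\Vv_j=0$, one has $k(E)=L-r$ at all but countably many points of an unbounded open set.
\end{theo}

Behind this criterion lies a classification. The transfer matrices at a real energy belong to the group U$(L,L)$ preserving the current form $\langle u,u'\rangle=\imath\,u^*\Jj u'$. Let $G_E\subset{\rm GL}(2L,\CC)$ be the Zariski closure of the group they generate, $G_E^0$ its identity component, $\fg_E$ its Lie algebra and $\fg_E^\RR=\fg_E\cap{\rm u}(L,L)$. The Lyapunov exponents on a $\fg_E$-invariant subspace are defined by observing the random product at its returns to $G^0_E$.

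\begin{theo}
\label{theo-class}
For every wire and all but countably many $E\in\RR$, the group $G_E$ is reductive and $\CC^{2L}$ is a direct sum of irreducible $\fg_E$-modules $U$, each of which is of one of two kinds.

\vspace{.1cm}

\noindent {\rm (i) Closed modules.} There is $\eta>0$ such that the eigenvalues on $U$ of every transfer matrix over $n$ cells which lies in $G^0_E$ satisfy $|\ln|\lambda||\geq\eta n$. No Lyapunov exponent on $U$ vanishes.

\vspace{.1cm}

\noindent {\rm (ii) Open modules.} The current form is non-degenerate on $U$. One has $U=U_1\otimes U_0$, and $\fg^\RR_E$ acts as $\fh\oplus\fk$, where $\fk$ is a Lie algebra of skew-hermitian matrices on $U_0$ and $(\fh,U_1)$ is in the table below, up to isomorphism and the sign of the form. The numbers of positive and of vanishing Lyapunov exponents on $U$ are those of the table, multiplied by $\dim U_0$.
\end{theo}

\begin{center}
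\small
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|c|c|c|c|}
\hline
$\fh$ & $U_1$ & signature & positive & vanishing \\
\hline
$0$ & $\CC$ & $(1,0)$ & $0$ & $1$ \\
su$(p,q)$, $p\geq q\geq 1$ & $\CC^{p+q}$ & $(p,q)$ & $q$ & $p-q$ \\
sp$(2n,\RR)$ & $\CC^{2n}$ & $(n,n)$ & $n$ & $0$ \\
so$^*(2n)$, $n\geq 3$ & $\CC^{2n}$ & $(n,n)$ & $2\lfloor n/2\rfloor$ & $2n-4\lfloor n/2\rfloor$ \\
so$(n,2)$, $n\geq 3$ & (half-)spin & $(m,m)$, $m=2^{\lfloor (n-1)/2\rfloor}$ & $m$ & $0$ \\
su$(n,1)$ & $\Lambda^l\CC^{n+1}$, $1<l<n$ & $\bigl(\binom{n}{l},\binom{n}{l-1}\bigr)$ & $\binom{n-1}{l-1}$ & $\binom{n-1}{l}+\binom{n-1}{l-2}$ \\
\hline
\end{tabular}
\end{center}

A conducting channel therefore has one of three origins. In the first two rows it is an excess of right or left movers in an invariant subspace. In the fourth row with odd $n$ it is Kramers' degeneracy; this is the mechanism established by Sadel and Schulz-Baldes \cite{SS}. The last row with $n\geq 4$ seems not to have been noticed for disordered systems. Every row occurs, as is shown in Section~\ref{sec-examples}.

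To exclude absolutely continuous spectrum it is now enough to find two configurations and one complex energy with $\det(M^z(\omega)-M^z(\omega'))\neq 0$. Taking $|z|$ large gives explicit conditions.

\begin{coro}
\label{coro-explicit}
The backscattering rank satisfies:

\vspace{.1cm}

\noindent {\rm (i)} $r\geq\rank(V-V')$ for any two Jacobi cells $(A,V),(A',V')\in\Sigma$.

\vspace{.1cm}

\noindent {\rm (ii)} $r\geq\rank\int_0^1dx\,(V(x)-V'(x))$ for any two Schr\"odinger cells $V\geq V'$ in $\Sigma$.

\vspace{.1cm}

\noindent {\rm (iii)} $r\geq\frac{1}{2}\rank\,[\Jj,e^{\Jj\Vv}e^{-\Jj\Vv'}]$ for any two Dirac cells $(\Ww,\Vv),(\Ww',\Vv')\in\Sigma$.

\vspace{.1cm}

\noindent If one of these matrices is invertible, then $\gamma_L^E>0$ for all but countably many $E$, and the spectrum is almost surely singular.
\end{coro}

The results say nothing about the exceptional energies, nor about the finer nature of the singular spectrum. For almost every configuration, Theorem~\ref{theo-main}(ii) is the conclusion of Kotani theory \cite{KS,SS}. The proof given here does not use that theory. Since it covers each typical configuration, the spectral statements also hold for all ergodic measures with support $\Sigma^\ZZ$.

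The proof compares different energies. Outside a countable set, the groups $G_z$, $z\in\CC$, are conjugate under field automorphisms of $\CC$ (Section~\ref{sec-generic}). The behaviour of the Floquet multipliers as $z\to\imath\infty$ then forces $G_z$ to be reductive and its Lie algebra to contain an involution (Section~\ref{sec-group}). At a real energy, the monotonicity of the transfer matrices in $E$ shows that a module is closed unless the Lie algebra contains a generator of positive energy on it, and such a generator leads to the table (Section~\ref{sec-Lyap}). The spectral consequences are drawn in Sections~\ref{sec-mult} and \ref{sec-exist}.

\vspace{.1cm}

We next compare these statements with earlier mathematical work. For $L=1$, Theorem~\ref{theo-main}(iii) is the classical fact that a truly random Weyl function rules out absolutely continuous spectrum; see \cite{DSS} for continuum Bernoulli models. For $L>1$, Kotani and Simon \cite{KS} obtain information on the potential only if all exponents vanish, and the intermediate case is known to be difficult \cite{GJY}. Positivity of the smallest exponent is usually derived from the theorems of Guivarc'h-Raugi and Goldsheid-Margulis \cite{GR,GM}, which require knowledge of $G_E$. This group has been computed model by model. Goldsheid \cite{Gol} treated irreducible families of real potentials with a difference of rank one, and his condition is the basis of the localization theorem in \cite{MS}. Continuum Schr\"odinger and Dirac models are analyzed in \cite{BS,BZ}; see also the review \cite{Bou}. In \cite{SS,LSS} it is a hypothesis that the group is as large as the symmetry class allows. To our knowledge, neither a necessary and sufficient condition nor a list of the possible groups was available. In another direction, the conducting channel of \cite{SS} has since been found in half-plane models \cite{BC}.

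The table itself is Satake's list of embeddings of hermitian symmetric spaces into Siegel spaces \cite{Sat,Del}. Filip \cite{Fil} proved that it governs the vanishing exponents of the Kontsevich-Zorich cocycle, and he bounded the number of positive exponents from below by the rank of a second fundamental form. His theorems were the model for ours. The use of a one-parameter subgroup with two weights also comes from Hodge theory \cite{Del,Ser}. In those settings the Hodge structure is supplied by geometry. For a wire it has to be produced from the dependence on the energy, and it exists only on the open modules.

\vspace{.1cm}

In physics, perfectly conducting channels on a whole interval of energies are attributed to channel imbalance or to odd time reversal symmetry \cite{EM}. Theorem~\ref{theo-class} shows that exactly one family has to be added once arbitrary disorder is admitted. It contains an irreducible wire with real coefficients and four conducting channels out of ten (Proposition~\ref{prop-ten}). There is no conflict with the tenfold way, because the constraint on the disorder in this wire does not come from a unitary or antiunitary symmetry.

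\section{Transfer matrices and Weyl planes}
\label{sec-transfer}

Here we isolate the two properties of the transfer matrices on which the argument rests. At the left end of the $j$th cell, a solution of $H\psi=z\psi$ is described by the vector $\Phi_j\in\CC^{2L}$ given in the three cases by $\psi(j-)$, by $(\psi(j),\partial\psi(j))$ and by $(A_{j-1}^*\psi_{j-1},\psi_j)$. Then $\Phi_{j+1}=T^z_{\sigma_j}\Phi_j$ with an invertible matrix $T^z_\sigma$ which is entire in $z$ and continuous in $(z,\sigma)$. For a word $w=\sigma_0\ldots\sigma_{n-1}$ of length $|w|=n$ set $T^z_w=T^z_{\sigma_{n-1}}\cdots T^z_{\sigma_0}$, and let $w^\infty$ be its periodic repetition.

Put $S=\imath\Jj=P_+-P_-$ with orthogonal projections $P_\pm$ of rank $L$, so that $\langle u,u\rangle=|P_+u|^2-|P_-u|^2$. The adjoint with respect to this form is $A^\dagger=SA^*S$. The terms positive, isotropic and orthogonal, when applied to subspaces, refer to this form. A plane is a subspace of dimension $L$.

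\begin{lemma}
\label{lem-basic}
{\rm (i)} There are matrices $Q_w(z,\zeta)$, continuous in $(z,\zeta)$, such that
\begin{equation}
\label{eq-Green}
(T^z_w)^*\Jj\,T^\zeta_w-\Jj\;=\;(\zeta-\overline{z})\,Q_w(z,\zeta)\;.
\end{equation}
One has $Q_w(z,z)\geq 0$, and $Q_w(z,z)\geq c_z>0$ uniformly in the words of length $2$.

\vspace{.1cm}

\noindent {\rm (ii)} For each $w$ there is a function $\ell$ tending to infinity such that the eigenvalues $\lambda$ of $T_w^{\imath y}$ satisfy $|\ln|\lambda||/\ell(|y|)\to 1$ as $y\to\pm\infty$.
\end{lemma}

\Proof (i) This is Green's formula. The number $u^*Q_w(z,\zeta)u'$ is the scalar product, over the cells of $w$, of the solutions with initial data $u$ and $u'$. The lower bound holds because $\Sigma$ is compact and a solution vanishing on two adjacent cells is zero.

(ii) Let $n=|w|$, and let $\psi$ be a Floquet solution for $w^\infty$ with multiplier $\lambda=e^{\imath\kappa n}$. In the Dirac case $f=\langle\psi,\psi\rangle$ is continuous and satisfies $\partial f=-2y|\psi|^2$ and $f(x+n)=|\lambda|^2f(x)$. Hence $f$ has no zero and $|\partial f|\geq 2|y||f|$, so that $|\ln|\lambda||\geq n|y|$. Gronwall's inequality gives $\|(T_w^{\imath y})^{\pm1}\|\leq Ce^{n|y|}$, and we can take $\ell(y)=ny$.

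In the Schr\"odinger case $e^{-\imath\kappa x}\psi$ is a periodic eigenfunction of $(-\imath\partial+\kappa)^2+V$. The first term is a normal operator. Thus $|\imath y-\kappa^2|\leq\|V\|_\infty$ for a suitable choice of $\kappa$ modulo $2\pi/n$, and $\ell(y)=n\sqrt{y/2}$. In the Jacobi case the same substitution makes $\imath y$ an eigenvalue of a matrix of norm at most $Ce^{|\Im m(\kappa)|}$, while $\|(T_w^{\imath y})^{\pm1}\|\leq C|y|^n$ for $|y|\geq 1$. So $\ell(y)=n\ln y$.
\eop

Lemma~\ref{lem-basic} remains true if $(z,\Jj)$ is replaced by $(-z,-\Jj)$, and also if $(T_\sigma,\Jj)$ is replaced by $(T_\sigma^{-1},-\Jj)$. Whatever is deduced from it therefore has counterparts for the lower half-plane and for the left half-line. For a given $\omega$, let $T_n^z$ be the transfer matrix of $\sigma_0\ldots\sigma_{n-1}$.

\begin{lemma}
\label{lem-Weyl}
For $\Im m(z)>0$, the space $F^z(\omega)=\{u\,|\,T^z_nu\to 0\}$ is a positive definite plane. It is continuous in $(z,\omega)$ and analytic in $z$, and $(T^z_n)^{-1}F\to F^z(\omega)$ for every non-negative plane $F$.
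\end{lemma}

\Proof By \eqref{eq-Green} the sequence $\langle T_nu,T_nu\rangle$ is non-increasing, and it drops by at least $2c_z\Im m(z)|T_nu|^2$ over two cells. Hence $F^z(\omega)$ is positive definite and has dimension at most $L$. If the sequence stays non-negative, then $\sum_n|T_nu|^2<\infty$. This is the case for all vectors of any limit point of the planes $T_n^{-1}F$. So $F^z(\omega)$ is the only limit point, and the only plane on which all the sequences stay non-negative. The latter condition is closed, which gives continuity. Non-negative planes are graphs of contractions from $\Ran P_+$ to $\Ran P_-$, so analyticity follows from Vitali's theorem.
\eop

The contraction whose graph is $F^z(\omega)$ is the reflection matrix $R^z(\omega)$, and the Weyl matrix is defined by $F^z(\omega)=\{(a,M^z(\omega)a)\,|\,a\in\CC^L\}$. On this plane the current form equals $2\,\Im m(M^z)$. Clearly
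\begin{equation}
\label{eq-codim}
\rank\bigl(M^z(\omega)-M^z(\omega')\bigr)\;=\;L-\dim\bigl(F^z(\omega)\cap F^z(\omega')\bigr)\;.
\end{equation}
For $\Im m(z)\neq0$, the matrix $T^z_w$ has no eigenvalue on the unit circle, by \eqref{eq-Green} for the word $ww$. For $\Im m(z)>0$ let $\Pi_+^z$ and $\Pi^z_-$ be its Riesz projections for the inside and the outside of the circle. Then $\Ran\Pi^z_+=F^z(w^\infty)$ is positive definite, and $\Ran\Pi^z_-$ is negative definite.

\section{Generic energies and Floquet multipliers}
\label{sec-generic}

Fix a countable dense set $\Sigma_0\subset\Sigma$. From now on words are formed from $\Sigma_0$ unless stated otherwise. Let $\Rr$ be the countable ring of entire functions generated by the entries of $(T^z_\sigma)^{\pm1}$, $\sigma\in\Sigma_0$, and all their derivatives. Let $\KK$ be its field of fractions. We call $z\in\CC$ {\it generic} if no non-zero element of $\Rr$ vanishes at $z$. All but countably many points are generic, and these are the energies at which the theorems will be proved. For $z\in\CC$, the Zariski closure $G_z$ of the semigroup $\{T^z_w\}$ is a group. By continuity it contains $T^z_\sigma$ for all $\sigma\in\Sigma$. We use standard facts about algebraic groups from \cite{Bor}.

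\begin{lemma}
\label{lem-generic}
Let $z$ be generic.

\vspace{.1cm}

\noindent {\rm (i)} A non-zero meromorphic germ at $z$ which is algebraic over $\KK$ has neither a zero nor a pole at $z$.

\vspace{.1cm}

\noindent {\rm (ii)} The set $\WM=\{w\,|\,T^z_w\in G^0_z\}$ does not depend on $z$. Every word has a power in $\WM$, and the $T^z_w$ with $w\in\WM$ are Zariski dense in $G^0_z$.

\vspace{.1cm}

\noindent {\rm (iii)} There is a derivation $\delta$ of the field $\CC$ with $\delta(f(z))=(\partial_zf)(z)$ for all $f\in\Rr$.
\end{lemma}

\Proof (i) The germ $f$ solves a polynomial equation over $\Rr$ with a non-zero constant coefficient. If $f(z)=0$, this coefficient vanishes at $z$, which is impossible. The same applies to $1/f$.

(ii) Evaluation at two generic points $z,z'$ embeds the countable field $\KK$ into $\CC$ in two ways. Both images leave a transcendence degree equal to the continuum. So there is an automorphism of $\CC$ sending each $T^z_w$ to $T^{z'}_w$. It is a homeomorphism for the Zariski topology and hence sends $G^0_z$ to $G^0_{z'}$. The other claims hold since $G^0_z$ is open and of finite index.

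(iii) In characteristic zero every derivation of a subfield extends to the whole field.
\eop

By (i), evaluation at a generic point embeds any field of such germs into $\CC$. It therefore preserves ranks and commutes with the formation of kernels, spans and characteristic polynomials. This will be used repeatedly.

Now fix a word $w$. A monic factor of the characteristic polynomial of $T^z_w$ with meromorphic coefficients has locally bounded roots, so its coefficients are analytic. In particular, the square-free part over $\KK$ has entire coefficients. Let $D_w$ be the zero set of its discriminant. This is a closed discrete set without generic points. Near a point outside $D_w$, the distinct eigenvalues $\lambda_j(z)$ and their Riesz projections $\Pi^z_j$ are analytic and algebraic over $\KK$. If the point lies in the closed upper half-plane, set $\epsilon_j=1$ if $|\lambda_j(z)|<1$ at nearby $z$ with $\Im m(z)>0$, and $\epsilon_j=-1$ otherwise. Then
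$$
h^z_w\;=\;\Pi^z_+-\Pi^z_-\;=\;\sum_j\epsilon_j\,\Pi^z_j\;,
$$
and this formula continues $\Pi_\pm^z$ analytically from the upper half-plane across $\RR\setminus D_w$. At real points $\Ran\Pi_+^E$ is non-negative and $\Ran\Pi^E_-$ is non-positive. The field generated by $\KK$ and the entries of $\Pi^z_+$ is denoted by $\FF$.

\begin{lemma}
\label{lem-Floquet}
{\rm (i)} If $E\in\RR\setminus D_w$ and $|\lambda_j(E)|=1$, then $\Ran\Pi_j^E$ is definite with sign $\epsilon_j$.

\vspace{.1cm}

\noindent {\rm (ii)} Let $\chi(z,\lambda)$ be a monic polynomial in $\lambda$ of positive degree, with entire coefficients, whose roots are eigenvalues of $T^z_w$. Then $\chi(E,\cdot)$ has a root of modulus one for all $E$ in some interval.
\end{lemma}

\Proof (i) Since $(T_w^E)^\dagger=(T^E_w)^{-1}$, the adjoint of the Riesz projection of $\lambda$ is that of $1/\overline{\lambda}$. So $\Pi_j^E$ is its own adjoint and its range is non-degenerate. This range is also a limit of definite subspaces of sign $\epsilon_j$. Hence it is definite.

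(ii) Suppose that there is no root of modulus one for any $E\in\RR\setminus D_w$. Let $f(z)$ be the product of the roots inside the unit circle and of the inverses of those outside. This function is analytic on $\CC\setminus D_w$ and bounded by $1$, hence a non-zero constant. But $f(\imath y)\to0$ by Lemma~\ref{lem-basic}(ii). Thus some branch $\lambda_j$ of the roots has modulus one at some $E\notin D_w$. By (i) its spectral subspace stays definite at nearby real energies, and so $|\lambda_j|=1$ there as well.
\eop

\section{The Furstenberg group}
\label{sec-group}

This section derives the algebraic properties of $G_z$ and identifies the backscattering rank as an invariant of its Lie algebra $\fg_z$.

\begin{proposi}
\label{prop-reductive}
For generic $z$, the action of $G_z$ on $\CC^{2L}$ is completely reducible. In particular, $G_z$ is reductive.
\end{proposi}

\Proof Let $\fr$ be the radical of the $\KK$-algebra spanned by the $T_w$. It is the kernel of the trace form. At each generic $z$ it therefore specializes to the radical $\fr_z$ of the complex algebra spanned by the $T^z_w$. We have to show that $\fr=0$. If not, let $m\geq1$ be maximal with $\fr^m\neq0$, and consider the invariant subspace $N=\fr^m\KK^{2L}$. At a generic real $E$ the algebra, and hence $\fr_E$, is stable under $\dagger$. For $a,b\in\fr_E^m$ one gets $\langle au,bu'\rangle=\langle u,a^\dagger bu'\rangle=0$. So $N$ specializes to an isotropic subspace, on which $T^E_w$ has no eigenvalue of modulus one by Lemma~\ref{lem-Floquet}(i). This contradicts Lemma~\ref{lem-Floquet}(ii) for the characteristic polynomial of $T_w$ on $N$.
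\eop

\begin{proposi}
\label{prop-involution}
Let $z$ be generic with $\Im m(z)\geq0$, and let $w$ be a word. Then $t\,\Pi_+^z+t^{-1}\Pi^z_-\in G^0_z$ for all $t\neq0$. Hence $h^z_w\in\fg_z$.
\end{proposi}

\Proof The semisimple part $\sum_j\lambda_j\Pi_j$ of $T_w^z$ lies in $G_z$. The algebraic group it generates consists of all $\sum_jt_j\Pi_j$ such that $\prod_jt_j^{m_j}=1$ for every integer vector $(m_j)$ with
\begin{equation}
\label{eq-relation}
\prod_j\lambda_j(z)^{m_j}\;=\;1\;.
\end{equation}
It is thus enough to show that \eqref{eq-relation} implies $\sum_jm_j\epsilon_j=0$. By Lemma~\ref{lem-generic}(i) the relation holds identically near $z$. Continue it within the upper half-plane, avoiding $D_w$, to points $\imath y$ with $y$ large. No eigenvalue crosses the unit circle on the way. Now divide $\sum_jm_j\ln|\lambda_j(\imath y)|=0$ by $\ell(y)$ and apply Lemma~\ref{lem-basic}(ii).
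\eop

\begin{lemma}
\label{lem-orbit}
Let $z$ be generic and $U$ a $\fg_z$-invariant subspace. Let $s=\pi_+-\pi_-$ be an involution of $U$ in $\fg_z|_U+\CC\one$, with eigenspaces $U_\pm=\Ran\pi_\pm$. Then the orbit $G^0_zU_+$ is Zariski closed in the Grassmannian, and the three numbers
$$
\max_{F,F'\in G^0_zU_+}\dim\frac{F}{F\cap F'}\;,\qquad
\max_{g\in G^0_z}\,\rank(\pi_-g\pi_+)\;,\qquad
\max_{B\in\fg_z|_U,\;[s,B]=-2B}\rank B
$$
have a common value, denoted by $\rk(U,s)$.
\end{lemma}

\Proof The commutator with $s$ grades the reductive Lie algebra $\fg_z|_U$ in the degrees $-2,0,2$. The degrees $0$ and $2$ form a parabolic subalgebra, which is the stabilizer of $U_+$. So the orbit is a flag variety and is closed. The subspaces $e^BU_+$ with $B$ of degree $-2$ fill a dense open part of it, and $e^BU_+$ is the graph of $B:U_+\to U_-$. The maximal rank is attained on every dense subset, which proves the equalities.
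\eop

As $G^0_z$ is an irreducible variety, the second expression shows that $\rk(\,\cdot\,,h_w^z)$ is additive over direct sums of invariant subspaces. For a fixed word $w$ put $\Xx_z=G^0_z\Ran\Pi^z_+$.

\begin{proposi}
\label{prop-rank}
Let $z$ be generic with $\Im m(z)\geq 0$.

\vspace{.1cm}

\noindent {\rm (i)} If $\Im m(z)>0$, then $F^z(\omega)\in\Xx_z$ for all $\omega$. If $z=E$ is real and the limit $F^{E+\imath0}(\omega)$ exists, then it lies in $\Xx_E$.

\vspace{.1cm}

\noindent {\rm (ii)} $r=\rk(\CC^{2L},h^z_w)$.
\end{proposi}

\Proof (i) Let $\Im m(z)>0$. For $v\in\WM$, Lemma~\ref{lem-Weyl} gives $F^z(v^\infty)=\lim_n(T_v^z)^{-n}\Ran\Pi^z_+\in\Xx_z$. The configurations $v^\infty$ are dense, and the first claim follows by continuity.

The variety $\Xx_E$ is the Zariski closure of the planes $T^E_v\Ran\Pi_+^E$, $v\in\WM$. It is hence cut out by homogeneous polynomials in the Pl\"ucker coordinates whose coefficients are values at $E$ of elements of $\FF$. Take one of them and evaluate its coefficients at $z$ in a small disc around $E$. By Lemma~\ref{lem-generic}(i) the resulting polynomial vanishes on all $T^z_v\Ran\Pi_+^z$. For generic $z$ in the upper half of the disc it thus vanishes on $\Xx_z$, and so on $F^z(\omega)$. By continuity it vanishes on $F^z(\omega)$ throughout that half-disc, and one can pass to the limit.

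(ii) For $\Im m(z)>0$ the Weyl planes $F^z(vw^\infty)=(T^z_v)^{-1}\Ran\Pi^z_+$, $v\in\WM$, are Zariski dense in $\Xx_z$. With (i) and \eqref{eq-codim} this gives
$$
\max_{\omega,\omega'}\,\rank\bigl(M^z(\omega)-M^z(\omega')\bigr)\;=\;\rk(\CC^{2L},h_w^z)\;=\;\max_{v\in\WM}\,\rank(\Pi^z_-T^z_v\Pi^z_+)\;.
$$
The second equality also holds at generic real points. The matrices on the right have entries in $\FF$, so their ranks are the same at all generic points of the closed upper half-plane. Finally, the maximum in \eqref{eq-rank} is attained on an open set of $z$, hence at a generic one.
\eop

The last result of this section describes the derivative with respect to the energy. Write $Q_w=Q_w(E,E)$, and note that $\Jj\fg^\RR_E$ consists of hermitian matrices. As $G_E$ is stable under $g\mapsto(g^\dagger)^{-1}$, one has $\fg_E=\fg^\RR_E\oplus\imath\,\fg_E^\RR$.

\begin{proposi}
\label{prop-Y}
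For generic $E\in\RR$ there is a hermitian matrix $Y$ such that, for all words $w$,
\begin{equation}
\label{eq-Y}
Q_w-(T^E_w)^*\,Y\,T^E_w+Y\;\in\;\Jj\fg^\RR_E\;.
\end{equation}
\end{proposi}

\Proof Apply the derivation of Lemma~\ref{lem-generic}(iii) entrywise and put $c(g)=g^{-1}\delta(g)$ for $g\in G_E$. Then $c(g_1g_2)=g_2^{-1}c(g_1)g_2+c(g_2)$. Let the polynomials $f_1,\ldots,f_m$ generate the ideal of $G_E$, and let $f_i^\delta$ be obtained by applying $\delta$ to the coefficients. From $f_i(g)=0$ one gets
$$
df_i(g)\bigl(g\,c(g)\bigr)\;=\;-f_i^\delta(g)\;,\qquad i=1,\ldots,m\;.
$$
The common kernel of the $df_i(g)$ is the tangent space $g\,\fg_E$. By Cramer's rule, $c$ is therefore a regular map from $G_E$ to ${\rm gl}(2L,\CC)/\fg_E$. Hence $(X,t)\mapsto(g^{-1}Xg+t\,c(g),t)$ is a rational right action of $G_E$ on $({\rm gl}(2L,\CC)/\fg_E)\oplus\CC$. It is completely reducible by Proposition~\ref{prop-reductive}, so it has a fixed vector $(-X_0,1)$. This means that $c(g)-g^{-1}X_0g+X_0\in\fg_E$.

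For $g=T_w^E$ one has $\Jj g^{-1}=g^*\Jj$, and \eqref{eq-Green} gives $\Jj c(g)=g^*\Jj\,\partial_zT^z_w|_{z=E}=Q_w$. Multiplying the last inclusion by $\Jj$ and taking hermitian parts proves \eqref{eq-Y}, with $Y$ the hermitian part of $\Jj X_0$.
\eop

\section{The Lyapunov spectrum}
\label{sec-Lyap}

In this section a generic $E\in\RR$ is fixed and dropped from the notation. Cut the random product at its successive returns to $G^0$. The pieces are independent and identically distributed, and their lengths have exponential tails because $G/G^0$ is finite. The support of their law generates a semigroup containing all $T_w$ with $w\in\WM$, which is Zariski dense in $G^0$. The Lyapunov exponents of this {\it induced walk} are those of the wire multiplied by the mean length. Two known theorems will be applied to it.

\vspace{.1cm}

\noindent (A) For a Zariski dense random walk with finite first moment on a Zariski connected real reductive group, the Lyapunov exponents in a rational representation are the values of its restricted weights at one vector. No restricted root vanishes at this vector (\cite{GR,GM}; see also \cite[Chapter~10]{BQ}).

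\vspace{.1cm}

\noindent (B) For a random walk on GL$(m,\CC)$ with finite second moment, $\frac1n$ times the logarithm of the spectral radius of the $n$th product converges almost surely to the top Lyapunov exponent \cite{AS}. By passing to exterior powers, the moduli of the other eigenvalues give the other exponents.

\vspace{.1cm}

An irreducible $\fg$-submodule $U\subset\CC^{2L}$ is called {\it open} if there is $X\in\fg^\RR$ with $u^*\Jj Xu>0$ for all non-zero $u\in U$. Otherwise it is called {\it closed}.

\begin{proposi}
\label{prop-open}
An open module $U$ has the properties stated in {\rm Theorem~\ref{theo-class}(ii)}. Let $(p,q)$ be its signature and $r(U)$ the number of its positive Lyapunov exponents, which is also the number of the negative ones. There is a positive definite subspace $U_+\subset U$ of dimension $p$ such that, for every word $w$,
\begin{equation}
\label{eq-open}
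\Pi_+U\;\in\;G^0\,U_+\;,\qquad \rk(U,h_w)\;=\;r(U)\;.
\end{equation}
\end{proposi}

\Proof Put $Z=-\imath X|_U$. Then $\langle u,Zu'\rangle$ is a scalar product, so the current form is non-degenerate on $U$. Let $\fl=\fg^\RR|_U$. By Schur's lemma its center consists of imaginary scalars. The elements of $\fl$ commuting with $Z$ are skew-adjoint for the above scalar product. In particular $X|_U$ is semisimple and lies in a Cartan subalgebra $\ft$ of $\fl$, and $\ft$ has imaginary weights. The weight spaces $U_\mu$ are mutually orthogonal, and $U_\mu$ is definite with the sign of $\mu(Z)$. Define $s=\sgn(Z)$, with eigenspaces $U_\pm$ of dimensions $p$ and $q$.

\vspace{.1cm}

\noindent {\bf Claim:} $s\in\imath\,[\fl,\fl]+\RR\one$.

\vspace{.1cm}

Let $e$ be a root vector of the complexification of $\fl$, with root $\alpha$. Then $e^\dagger$ has root $-\alpha$. After scaling $e$, there is a sign $\tau$ such that $e$ and $f=\tau e^\dagger$ are part of a standard sl$_2$-triple. The space $U$ is a direct sum of strings $u,fu,\ldots,f^mu$, where $u\in U_\mu$ and $eu=0$. Along a string,
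$$
\langle f^ju,f^ju\rangle\;=\;\tau\,j\,(m-j+1)\,\langle f^{j-1}u,f^{j-1}u\rangle\;.
$$
If $\tau=1$, the sign is constant and $[s,e]=0$. If $\tau=-1$, the signs alternate. But they are the signs of the arithmetic progression $\mu(Z)-j\alpha(Z)$. Hence $m\leq1$ for every string, and $[s,e]=2\sgn(\alpha(Z))\,e$. The commutator with $s$ is thus a derivation of the complexification of the semisimple algebra $[\fl,\fl]$. It is inner, so by Schur's lemma the traceless part of $s$ lies in that complexification. Since $s^\dagger=s$, the claim follows.

\vspace{.1cm}

All roots are imaginary on $\ft$, so the simple ideals $\fh_j$ of $\fl$ have simple complexifications. Accordingly $U=\bigotimes_jU_j$, and $s$ is a scalar plus $\sum_js_j$ with $\imath s_j\in\fh_j$. As $s$ has at most two eigenvalues, at most one term, say $s_1$, is non-zero. The remaining ideals and the center commute with $s$. They are skew-adjoint for the scalar product $\langle u,su'\rangle$ and make up $\fk$. If $s$ is a scalar, we are in the first row of the table.

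Otherwise conjugation by $s$ is a Cartan involution of the non-compact algebra $\fh=\fh_1$. The element $\imath s_1$ is central in the maximal compact subalgebra and has exactly two eigenvalues on the irreducible module $U_1$. The pairs $(\fh,U_1)$ with these properties were classified by Satake \cite{Sat} (see also \cite[Section~1.3]{Del} and \cite{Fil}), and they are the other five rows.

We turn to the exponents. With adjoints taken for $\langle u,su'\rangle$, the non-compact part of the Cartan decomposition is
$$
\fp\;=\;\{B+B^*\,|\,B\in\fg|_U,\;[s,B]=-2B\}\;.
$$
By Harish-Chandra's construction of strongly orthogonal roots \cite[Chapter~VII]{Kna}, a maximal abelian subspace of $\fp$ has the form $\fa=\{\sum_ja_j(e_j+e_j^*)\,|\,a_j\in\RR\}$. Here the $e_j$ are root vectors with $[s,e_j]=2e_j$ which belong to commuting sl$_2$-triples. Each triple acts by singlets and doublets. Since $e_ie_j=0$, no vector is in a doublet for two of them. So the non-zero restricted weights are the $\pm a_j$, and $2a_j$ is a restricted root. By (A), exactly the zero weights give vanishing exponents. Every element of $\fp$ is conjugate to one of $\fa$ and $\rank(B+B^*)=2\rank B$. Therefore
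$$
r(U)\;=\;\tfrac12\,\max_{a\in\fa}\,\rank a\;=\;\rk(U,s)\;.
$$
In rows two to six, $B$ runs through the rectangular, the symmetric and the antisymmetric matrices, the Clifford multiplications by vectors of $\CC^n$, and the contractions $\Lambda^l\CC^n\to\Lambda^{l-1}\CC^n$. Their maximal ranks form the fourth column of the table, and the fifth column follows.

Finally, $h_w$ preserves $U$ by Proposition~\ref{prop-involution}. The complementary subspaces $\Pi_+U$ and $\Pi_-U$ are non-negative and non-positive, so they have dimensions $p$ and $q$, and $U_+\cap\Pi_-U=\{0\}$. Hence $(t\Pi_++t^{-1}\Pi_-)U_+\to\Pi_+U$ as $t\to\infty$. By Proposition~\ref{prop-involution} and Lemma~\ref{lem-orbit}, $\Pi_+U$ lies in the orbit of $U_+$. As $\rk$ depends only on the orbit, \eqref{eq-open} follows.
\eop

\begin{proposi}
\label{prop-closed}
A closed module $U$ has the properties stated in {\rm Theorem~\ref{theo-class}(i)}. Given finitely many closed modules, there is $w\in\WM$ such that each of them carries $\dim\Pi_-U$ positive and $\dim\Pi_+U$ negative Lyapunov exponents.
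\end{proposi}

\Proof We first show that a form $u^*\Jj Xu$ with $X\in\fg^\RR$ which is non-negative on $U$ vanishes there. Among these forms choose one whose kernel $N\subset U$ has minimal dimension. For $g\in\exp(\fg^\RR)$, the form of $X+g^{-1}Xg$ is non-negative with kernel $N\cap g^{-1}N$. So $N$ is invariant. As $U$ is not open, $N=U$.

By the separation theorem for convex sets there is then a matrix $\rho$ with range $U$ in the closed cone
$$
\Cc\;=\;\{\rho\geq0\,|\,\Tr(\rho\,\Jj X)=0\mbox{ for all }X\in\fg^\RR\}\;.
$$
This cone is invariant under $\rho\mapsto g\rho g^*$ for $g\in G\cap{\rm U}(L,L)$.

Let $w\in\WM$ and $h=h_w$. By Proposition~\ref{prop-involution} both
$$
X\;=\;\tfrac{\imath}{2}(h+h^\dagger)\;=\;\imath\sum_{|\lambda_j|=1}\epsilon_j\Pi_j\;,\qquad
a\;=\;\tfrac12(h-h^\dagger)\;=\;\sum_{|\lambda_j|\neq1}\epsilon_j\Pi_j
$$
lie in $\fg^\RR$. By Lemma~\ref{lem-Floquet}(i), the form $u^*\Jj Xu=\sum_{|\lambda_j|=1}\epsilon_j\langle\Pi_ju,\Pi_ju\rangle$ is non-negative, and it is positive on every eigenvector with an eigenvalue of modulus one. So $U$ contains no such eigenvector, and $a=h$ on $U$. It follows that
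$$
\rho_0\;=\;\Pi_+\rho\,\Pi_+^*\;=\;\lim_{t\to\infty}e^{-2t}\,e^{ta}\rho\,(e^{ta})^*
$$
belongs to $\Cc$. Its range is $\Pi_+U$.

Transport $\rho_0$ along $w^\infty$ by setting $\rho_n=T_{2n}\rho_0T_{2n}^*\in\Cc$, and put $f_n=-\Tr(\rho_nY)$. Then $\rho_n\to0$ and $f_n\to0$. By \eqref{eq-Y} for words of length two and Lemma~\ref{lem-basic}(i),
$$
f_n-f_{n+1}\;\geq\;c_E\Tr(\rho_n)\;\geq\;\theta\,|f_n|\;,\qquad\theta\;=\;\frac{c_E}{\|Y\|+2c_E}\;.
$$
Hence $0\leq c_E\Tr(\rho_n)\leq f_n\leq(1-\theta)^nf_0$. So the eigenvalues of $T_w$ on $\Pi_+U$ have modulus at most $(1-\theta)^{|w|/4}$, where $\theta$ does not depend on $w$. The same argument in the backward direction treats $\Pi_-U$. This proves the bound $|\ln|\lambda||\geq\eta|w|$. By continuity it extends to all words over $\Sigma$ with $T_w\in G^0$.

By (B), no exponent on $U$ vanishes. Moreover, for almost every sufficiently long product of the induced walk, the numbers of eigenvalues on $U$ outside and inside the unit circle equal those of the positive and negative exponents. One such product serves finitely many modules, and so does a nearby word over $\Sigma_0$.
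\eop

\noindent {\bf Proof of Theorem~\ref{theo-class} and of Theorem~\ref{theo-main}(i).} An open module is non-degenerate and so has an invariant orthogonal complement. Split off open modules as long as possible, and decompose the rest by Proposition~\ref{prop-reductive}. This gives $\CC^{2L}=\bigoplus U$, with each open summand orthogonal to all the others. Propositions~\ref{prop-open} and \ref{prop-closed} now prove Theorem~\ref{theo-class}. With $w$ as in Proposition~\ref{prop-closed}, the number of positive exponents is
\begin{equation}
\label{eq-count}
L-k(E)\;=\;\sum_{U\;{\rm open}}r(U)\,+\sum_{U\;{\rm closed}}\dim\Pi_-U\;\geq\;\sum_U\rk(U,h_w)\;=\;r\;,
\end{equation}
by \eqref{eq-open} and Proposition~\ref{prop-rank}(ii).
\eop

Counting the negative exponents instead, and using $\sum_U\dim\Pi_+U=L$, one also finds
\begin{equation}
\label{eq-k}
k(E)\;=\;\sum_{U\;{\rm open}}\bigl(\dim U_+-r(U)\bigr)\;.
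\end{equation}

\section{Multiplicity of the absolutely continuous spectrum}
\label{sec-mult}

Up to a perturbation of finite rank of the resolvent, $H$ is the direct sum of two half-line operators. The absolutely continuous spectrum of the right one has multiplicity $\rank\Im m(M^{E+\imath0}(\omega))$ at almost every $E$, see \cite{GT}. We bound this rank from both sides.

\begin{proposi}
\label{prop-lower}
For every $\omega\in\Sigma^\ZZ$ one has $\rank\Im m(M^{E+\imath0}(\omega))\geq k(E)$ at almost every $E$.
\end{proposi}

\Proof Let $E$ be a generic point at which the boundary value exists. By Proposition~\ref{prop-rank}(i) its graph is $F=g\Ran\Pi^E_+$ with $g\in G^0_E$. For an open summand $U$, the plane $F$ contains $g\Pi_+U$, which lies in the orbit of $U_+$. By \eqref{eq-open} and Lemma~\ref{lem-orbit}, $\dim(F\cap U_+)\geq\dim U_+-r(U)$. These intersections are positive definite and mutually orthogonal. By \eqref{eq-k} they span a subspace of dimension at least $k(E)$.
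\eop

The upper bound follows an idea of Last and Simon \cite{LS}: absolutely continuous spectrum bounds the transfer matrices on average over the energy, uniformly in their position.

\begin{proposi}
\label{prop-upper}
For typical $\omega$ one has $\rank\Im m(M^{E+\imath0}(\omega))\leq k(E)$ at almost every $E$.
\end{proposi}

\Proof Let $\Im m(z)>0$ and write $T^z_n=\binom{A\;\,B}{C\;\,D}$ with respect to $\Ran P_+\oplus\Ran P_-$. From $T_n^*ST_n\leq S$ it follows that $D$ is invertible and that $BD^{-1}$ and $A-BD^{-1}C$ are contractions. Let $R_n^z$ be the reflection matrix of $\omega$ shifted by $n$ cells. For $u\in F^z(\omega)$ one has $P_-T_nu=R_nP_+T_nu$, and eliminating $P_-u$ gives
$$
(\one-BD^{-1}R_n)\,P_+T_nu\;=\;(A-BD^{-1}C)\,P_+u\;.
$$
The function $d_n(z)=\det(\one-BD^{-1}R_n)$ is analytic and bounded by $2^L$. With $a_n=2^L/|d_n|\geq1$ we obtain $|T_nu|\leq a_n|u|$ on $F^z(\omega)$, and this persists for almost all boundary values. By compactness and Lemma~\ref{lem-Weyl}, $\sup_n\|R_n^{\imath}\|<1$. So $|d_n(\imath)|$ is bounded below, and Jensen's inequality for bounded analytic functions yields
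\begin{equation}
\label{eq-Jensen}
\sup_n\int\frac{dE}{1+E^2}\;\ln a_n(E+\imath0)\;<\;\infty\;.
\end{equation}

Fix $m\geq 1$ and $0<c\leq1$. Let $I$ be the set of $E$ at which all these boundary values exist and $F^{E+\imath0}(\omega)$ has a subspace $N$ of dimension $m$ with $\langle u,u\rangle\geq c|u|^2$. For $E\in I$ and $n<n'$, let $s\geq 1$ be the $(L-m+1)$th largest singular value of $T=T^E_{n'}(T^E_n)^{-1}$. We claim that
\begin{equation}
\label{eq-singular}
s\;\leq\;2\,a_n\,a_{n'}/c\;.
\end{equation}
We may assume $s>1$. Decompose vectors as $x_1+x_2+x_3$ according to the spectral subspaces of $|T|$ for $[s,\infty)$, $(0,1/s]$ and $(1/s,s)$. Since $S|T|S=|T|^{-1}$, the matrix $S$ exchanges the first two subspaces and preserves the third, whose signature is $(j,j)$ with $j\leq m-1$. So there is a unit vector $u\in N$ for which $x=T_nu$ satisfies $P_+x_3=0$. Then
$$
c\;\leq\;\langle x,x\rangle\;\leq\;2\,|x_1|\,|x_2|\;\leq\;\frac{2}{s}\,|Tx|\,|x|\;\leq\;\frac{2}{s}\,a_{n'}\,a_n\;,
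$$
which is \eqref{eq-singular}.

By \eqref{eq-Jensen} and \eqref{eq-singular}, the integral $\int_I dE\,(1+E^2)^{-1}\ln s$ is bounded uniformly over all words occurring in the right half of $\omega$. As $\omega$ is typical, Fatou's lemma extends the bound to all words over $\Sigma$. Average over the random words of length $n$, divide by $n$ and apply Fatou's lemma again. It follows that $\gamma^E_{L-m+1}=0$, that is, $k(E)\geq m$, for almost all $E\in I$. Letting $c\downarrow0$ along a sequence completes the proof.
\eop

\noindent {\bf Proof of Theorem~\ref{theo-main}(ii).} By the two propositions the right half-line contributes the multiplicity $k(E)$. The inverse transfer matrices have the same singular values at real energies. By the remark after Lemma~\ref{lem-basic}, the left half-line therefore contributes $k(E)$ as well.
\eop

\section{Existence of conducting channels}
\label{sec-exist}

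The inequality in \eqref{eq-count} can be strict, since a channel may be evanescent at the energy considered. It remains to be shown that the modules responsible for $r<L$ cannot be closed at all energies.

\vspace{.2cm}

\noindent {\bf Proof of Theorem~\ref{theo-main}(iii).} If $r=L$, parts (i) and (ii) exclude absolutely continuous spectrum. Now let $r<L$, and suppose for a contradiction that $k(E)=0$ almost everywhere.

Fix $w\in\WM$. Let $\widetilde\Pi_\pm$ be the Riesz projections of $T_w^z$ for the inside and outside of the unit circle in the lower half-plane, continued across $\RR\setminus D_w$. The results on $\Pi_\pm$ hold for them with the opposite sign of the current form. This sign has no effect on whether a module is open. Choose $v\in\WM$ such that $g=T_v$ maximizes both $\rank(\Pi_-g\Pi_+)$ and $\rank(\widetilde\Pi_-g\widetilde\Pi_+)$ over $G^0$ at one generic real energy. By Lemma~\ref{lem-generic} it then does so at all of them. Consider the $T_w$-invariant subspace
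$$
N\;=\;\sum_{v'\in\WM}T_{v'}\bigl(\Ran\Pi_+\cap\ker(\Pi_-T_v)\bigr)\;\subset\;\FF^{2L}\;.
$$
It is non-zero because $\rank(\Pi_-T_v\Pi_+)=r<L$. Let $\chi$ be the characteristic polynomial of $T_w$ on $N$. Define $\widetilde N$ and $\widetilde\chi$ in the same way from $\widetilde\Pi_\pm$.

Let $E$ be generic and real. The matrix $T_v^E$ gives the maximal rank on each summand $U$. Hence $N$ specializes to the sum of those $U$ for which $\dim\Pi_+U>\rk(U,h_w)$, and similarly for $\widetilde N$. If $k(E)=0$, every open summand has $p=q=r(U)$ and so occurs in neither sum. On a closed summand $T_w^E$ has no eigenvalue of modulus one, so there $\Pi_\pm=\widetilde\Pi_\pm$. Thus $N$ and $\widetilde N$ specialize to the same sum of closed modules. Consequently, at almost every $E$, the polynomials $\chi$ and $\widetilde\chi$ coincide and have no root of modulus one.

Their coefficients are analytic in the respective half-planes and across $\RR\setminus D_w$, and they are bounded on bounded sets. They therefore join to entire functions. This contradicts Lemma~\ref{lem-Floquet}(ii).
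\eop

\noindent {\bf Proof of Theorem~\ref{theo-main}(iv).} Let $\sigma\in\Sigma_0$. If $E$ is generic and all eigenvalues of $T^E_\sigma$ have modulus one, there are no closed modules, and \eqref{eq-count} is an equality. It thus suffices to find an unbounded open set of energies with this spectral property.

For the Dirac operator, $e^{Ex\Jj}\psi(x)$ solves a linear equation with coefficient $e^{Ex\Jj}\Jj\Ww(x)e^{-Ex\Jj}$. By the Riemann-Lebesgue lemma, this converges weakly in $L^1$ to the part of $\Jj\Ww$ commuting with $\Jj$, which is skew-hermitian. Hence $T^E_\sigma=e^{\imath\kappa S}K+o(1)$ as $\kappa=E\to\infty$, with a unitary $K$ commuting with $S$. For the Schr\"odinger operator the same holds with $\kappa=\sqrt E$ and $K=\one$, after conjugation by $\diag(\kappa^{1/2}\one,\kappa^{-1/2}\one)\in{\rm U}(L,L)$. Choose $\kappa_0$ such that the spectra of $e^{\imath\kappa_0S}K$ on $\Ran P_+$ and $\Ran P_-$ are disjoint. For large $\kappa$ close to $\kappa_0$ modulo $2\pi$, the matrix $T^E_\sigma$ has two complementary definite invariant planes. All its eigenvalues then have modulus one.
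\eop

\section{Rank estimates and examples}
\label{sec-examples}

\noindent {\bf Proof of Corollary~\ref{coro-explicit}.} In each case we compare the two constant configurations, with Weyl matrices $M$ and $M'$, and use that the rank is lower semicontinuous.

(i) One has $M^{-1}=V-z-AMA^*$ and $\|M\|\leq1/\Im m(z)$. Hence $M^{-1}-M'^{-1}\to V-V'$ as $z\to\imath\infty$, and the left side has the same rank as $M-M'$.

(ii) Both Weyl matrices extend analytically to $z=-\kappa^2$ for large $\kappa$. There $-a^*Ma$ is the minimum of $\int_0^\infty dx\,(|\partial\psi|^2+\psi^*(V+\kappa^2)\psi)$ subject to $\psi(0)=a$, and the minimizer $\psi$ is the decaying solution. If $Ma=M'a$, using $\psi$ as a trial function for $V'$ shows that $(V-V')\psi=0$. The variational formula also shows that the Weyl matrix of any half-line $(x,\infty)$ is $-\kappa+\Oo(\kappa^{-1})$, uniformly in $x$. Thus $e^{\kappa x}\psi(x)=a+\Oo(|a|/\kappa)$ on $[0,1]$, and $\int_0^1dx\,(V-V')\,a=\Oo(|a|/\kappa)$ for all $a\in\ker(M-M')$. For large $\kappa$ the dimension of this kernel is therefore at most that of the kernel of the integral.

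(iii) Let $z=\imath y$ and let $\psi$ be a decaying solution. On $(0,1)$ one has $\partial\psi=(-yS+\Jj\Ww)\psi$ and $|P_-\psi|\leq|P_+\psi|$. Gronwall's inequality for $P_+\psi$ gives $|\psi(x)|\leq C|\psi(0+)|$, uniformly in $y>0$. Hence
$$
P_-\psi(0+)\;=\;e^{-y}P_-\psi(1-)-\int_0^1dx\;e^{-yx}P_-\Jj\Ww(x)\psi(x)\;=\;o(1)\,|\psi(0+)|\;.
$$
So the Weyl plane converges to $e^{-\Jj\Vv}\Ran P_+$ as $y\to\infty$, and $r\geq\rank(P_-gP_+)$ with $g=e^{\Jj\Vv}e^{-\Jj\Vv'}$. By the polar decomposition in U$(L,L)$, both off-diagonal blocks of $g$ have the same rank, namely $\frac12\rank\,[\Jj,g]$.
\eop

Let us see how the wires of \cite{SS} fit in. Time reversal symmetry means there that $(T^z_\sigma)^tT^z_\sigma=\one$. The Weyl planes are then isotropic for the bilinear form $u^tu'$. So the reflection matrices are antisymmetric in suitable bases, and $r$ is even. For odd $L$ this forces $r<L$. The Coupling Hypothesis of \cite{SS} says that $\CC^{2L}$ is a single module with Lie algebra so$^*(2L)$. It can be replaced by the condition $r=2\lfloor L/2\rfloor$ in the statements on the multiplicity. Indeed, $L-k(E)$ is even by Kramers' degeneracy \cite{SS}, so Theorem~\ref{theo-main} then gives multiplicity $0$ for even $L$, and $2$ on all of $\RR$ for odd $L$.

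\vspace{.1cm}

Next we realize the table. The first row occurs for $H=\Jj\partial$. Take $(\fh,U_1)$ from another row, with signature $(p,q)$ and $p\geq q$, and let $s$ be the involution from the proof of Proposition~\ref{prop-open}. Add $p-q$ negative directions on which $\fh$ acts trivially and $s=-1$. The resulting space can be identified with $\CC^{2L}$, $L=p$, in such a way that $s=S$. Then $\Jj\fh$ consists of hermitian matrices. In \eqref{eq-Dirac} put $\Ww=0$, and let $\Jj\Vv_j$ be uniformly distributed in a ball around $0$ in $\fh$. The transfer matrices are $e^{\imath ES}e^{\Jj\Vv_j}$. On $U_1$, the traceless part $X$ of $\imath S$ lies in $\fh$. So $\fg_E^\RR$ acts there as $\fh$, up to scalars. The module is open because $-\imath X$ has the same signs as $s$.

\begin{proposi}
\label{prop-ten}
There is a Dirac wire with $L=10$, $\Ww=0$ and real symmetric $\Vv_j$ such that $G^0_E$ acts irreducibly for every $E\in\RR$, and $H$ has almost surely absolutely continuous spectrum of multiplicity $8$ on all of $\RR$.
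\end{proposi}

\Proof Apply the construction to su$(5,1)$ acting on $\Lambda^3\CC^6$, which has signature $(10,10)$. The table gives $6$ positive and $8$ vanishing exponents, and Theorem~\ref{theo-main}(ii) gives the multiplicity. It remains to find a real basis. The matrix $S$ is the action of $\frac13\diag(1,1,1,1,1,-5)$, so $\Jj\in\fh$. Define an antilinear map $\Theta$ by $\alpha\wedge\Theta\beta=\langle\beta,\alpha\rangle\,e_1\wedge\ldots\wedge e_6$. It commutes with $\fh$. It sends each basis vector $e_I$ to plus or minus the complementary one, so it is antiunitary. Complementary basis vectors anticommute and have currents of opposite sign, whence $\Theta^2=\one$. On the fixed space of $\Theta$, the matrix $\Jj$ is an orthogonal complex structure. In a real orthonormal basis adapted to it, $\Jj$ has the form \eqref{eq-Dirac} and all $\Vv_j$ are real.
\eop

We close with an example in which the modules of Theorem~\ref{theo-class} depend on the energy and correspond to no invariant subspace of the potential. On $L^2(\RR,\CC^3)$ let
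$$
D\;=\;-\imath\,\Gamma\,\partial+B\;,\qquad\Gamma\;=\;\diag(1,1,-1)\;,\qquad B\;=\;\begin{pmatrix}0&b\\ b^*&0\end{pmatrix}\;,
$$
where $b$ is a smooth $\CC^2$-valued function made of independent bumps inside the cells. Then $D^2=-\partial^2+V$ with $V=B^2-\imath\,\Gamma(\partial B)$ is a Schr\"odinger wire. The values of $V$ have no common non-trivial invariant subspace if the derivatives of $b$ at its zeros span $\CC^2$ over $\RR$. For $E>0$, however, the solutions of $D^2\psi=E\psi$ split into those of $D\psi=\pm\sqrt E\,\psi$. Each of these systems has its transfer matrices in U$(2,1)$ and hence a vanishing exponent. So $[0,\infty)$ belongs to the absolutely continuous spectrum. Irreducibility of the potential can thus not replace the rank condition of Theorem~\ref{theo-main}.

\end{document}
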